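\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\epsilon{\varepsilon}
\def\ds{\displaystyle}
\allowdisplaybreaks

\begin{document}

\title{The speed of reaction-diffusion fronts within a turbulent drift:\\ Damk\"ohler's laws in the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the speed of a reaction-diffusion front advected by Kraichnan's model of incompressible turbulence. The results hold in any dimension $N\geq2$, for KPP, positive and ignition nonlinearities, and uniformly as the Reynolds and P\'eclet numbers tend to infinity at bounded Schmidt number. Let $\kappa$ be the molecular diffusivity, $\zeta$ the reaction rate and $M$ the intensity of the drift. If the roughness exponent $\xi$ of the drift exceeds $1$, as the Richardson--Kolmogorov value $4/3$ does, the speed is of order $\sqrt{\kappa\zeta}+\min(M,\sqrt{M\zeta})$. These are the two scaling laws proposed by Damk\"ohler in 1940. The linear law is false when $\xi<1$, and we find the power law which replaces it. We then obtain the exact asymptotics of the speed within a large drift, a small reaction or a large diffusion. For KPP nonlinearities and $N\geq3$, the asymptotic formula becomes an identity once $M$ exceeds an explicit threshold.
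\end{abstract}

\textbf{AMS Subject Classifications:} 35K57, 35R60, 60H15, 76F25, 80A25.

\section{Introduction and main results}\label{intro}

This paper is about the speed at which a flame travels through a turbulent fluid. The model is the reaction-advection-diffusion equation
\begin{equation}\label{eq}
\left\{
\begin{array}{l}
u_t=\kappa\Delta u+M\,q(Mt,x)\cdot\nabla u+\zeta f(u),\quad t>0,\ x\in\R^N,\vspace{3pt}\\
u(0,x)=u_0(x\cdot e),
\end{array}
\right.
\end{equation}
where $N\geq2$, $e$ is a unit vector and $\kappa,M,\zeta$ are positive parameters. The function $u_0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,+\infty)$.

The nonlinearity satisfies
\begin{equation}\label{cf}
\left\{
\begin{array}{l}
f\in C^1([0,1]),\quad f(1)=0,\quad f'(1)<0,\vspace{3pt}\\
\exists\,\theta\in[0,1),\quad f=0\hbox{ on }[0,\theta],\quad f>0\hbox{ on }(\theta,1).
\end{array}
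\right.
\end{equation}
This covers the ignition case $\theta>0$ and the positive case $\theta=0$. We say that $f$ is of KPP type if, moreover,
\begin{equation}\label{kpp}
0<f(u)\leq f'(0)\,u\quad\hbox{for all }u\in(0,1).
\end{equation}
We call $c_0(f)>0$ the minimal speed of the travelling fronts of $u_t=u_{xx}+f(u)$ (see \cite{AW}). It equals $2\sqrt{f'(0)}$ in the KPP case. Without drift, the solution of (\ref{eq}) moves at the laminar speed $c_0(f)\sqrt{\kappa\zeta}$.

The advection is the random field of Kraichnan \cite{Kr}, the standard model for the transport of a scalar by turbulence (see the review \cite{FGV}). Namely, $q=\partial_tW$, where $W$ is a centered Gaussian field with
$$\E\big[W(t,x)\otimes W(t',y)\big]=2\min(t,t')\,Q(x-y),$$
and (\ref{eq}) is understood in the sense of Stratonovich. The covariance is a smooth matrix field such that
\begin{equation}\label{cQ1}
\left\{
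\begin{array}{l}
Q(Oz)=O\,Q(z)\,O^T\quad\hbox{for every orthogonal matrix }O,\vspace{3pt}\\
\nabla\cdot Q=0,\quad Q(0)=I,\quad Q(z)=0\hbox{ for }|z|\geq1.
\end{array}
\right.
\end{equation}
Thus the drift is isotropic and incompressible. Its largest eddies have size $1$, velocity $M$ and turnover time $1/M$, and its eddy diffusivity is $M$. There are also eddies of all sizes between a viscous scale $\eta\in(0,1]$ and $1$. Setting $b(r):=1-e\cdot Q(re)e$, we assume that, for some $\xi\in(0,2)$ and $K\geq1$,
\begin{equation}\label{cQ2}
\left\{
\begin{array}{ll}
|I-Q(z)|\leq K|z|^\xi&\hbox{for all }z\in\R^N,\vspace{3pt}\\
b(r)\geq K^{-1}r^2\max(r,\eta)^{\xi-2}&\hbox{for }0<r\leq1.
\end{array}
\right.
\end{equation}
Richardson's law of relative diffusion corresponds to $\xi=4/3$. A typical example, for $\eta\leq1/2$, is a multiple of $\int_\eta^1Q_0(z/\rho)\rho^{\xi-1}d\rho$, where $Q_0=(\nabla\otimes\nabla-I\Delta)(\chi*\chi)$ and $\chi$ is a radial bump function supported in $B_{1/2}$. In this example $K$ does not depend on $\eta$. The limit of infinite Reynolds number is $\eta\to0$, and \emph{the constants in our theorems do not depend on $\eta$}. Some statements require that molecular diffusion dominate below the viscous scale:
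\begin{equation}\label{Sc}
\kappa\geq M\eta^\xi.
\end{equation}
This says that the Schmidt number is at most of order one, as it is in gases.

The front is wrinkled on many scales, so we measure its speed by the amount of fuel that it consumes. This is the bulk burning rate of Constantin, Kiselev, Oberman and Ryzhik \cite{CKOR}.

\begin{definition}[speeds of propagation] Let $\bar u(t,s):=\E\,u(t,se)$ and let
$$m(t):=\int_\R\big(\bar u(t,s)-u_0(s)\big)\,ds$$
be the mean burnt volume per unit area. We set
$$c_-:=\liminf_{t\to+\infty}\frac{m(t)}t\quad\hbox{and}\quad c_+:=\limsup_{t\to+\infty}\frac{m(t)}t.$$
\end{definition}

Damk\"ohler \cite{Dam} proposed two laws for the speed of a turbulent flame. If the reaction is fast ($\zeta\gg M$) and the laminar speed is small, the speed should be of order $M$, whatever the chemistry and the molecular diffusivity. If the reaction is slow ($\zeta\ll M$), it should be given by the laminar formula with $\kappa$ replaced by the total diffusivity $\kappa+M$.

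The mathematical theory of fronts within a large drift has mostly dealt with a steady periodic field $Mq(x)$, with $\kappa$ and $\zeta$ fixed. After the bounds of \cite{BHN,CKOR}, Zlato\v s \cite{Z1} and El Smaily and Kirsch \cite{EK} expressed the limit of the KPP speed divided by $M$ through the first integrals of $q$. It is also shown in \cite{EK} that, for $N=2$, linear growth is equivalent to the presence of unbounded periodic streamlines which are not orthogonal to $e$. The limit for general nonlinearities in shear flows is due to Hamel and Zlato\v s \cite{HZ}. In planar periodic flows the speed is comparable to the square root of the effective diffusivity, which gives $M^{1/4}$ for cellular flows \cite{NR,RZ,Z2}. Concerning time dependent drifts, Majda and Souganidis studied KPP fronts for flows with separated scales \cite{MS1} and for a fractal shear flow \cite{MS2}. Nolen and Xin \cite{NX} expressed the KPP speed in space-time random flows through a Lyapunov exponent (see also \cite{RV}). To our knowledge, the order of the speed was not known for an isotropic random flow with a long range of active scales.

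Our first theorem gives this order for all values of $M$ and $\zeta$. We define
$$\Theta_\xi(y):=\left\{\begin{array}{ll}
\sqrt y&\hbox{if }0<y\leq1,\vspace{2pt}\\
1&\hbox{if }y\geq1\hbox{ and }\xi\geq1,\vspace{2pt}\\
y^{(1-\xi)/(2-\xi)}&\hbox{if }y\geq1\hbox{ and }\xi<1.
\end{array}\right.$$

\begin{theorem}\label{main}
Assume (\ref{cf}), (\ref{cQ1}), (\ref{cQ2}) and (\ref{Sc}), and let $\xi\neq1$. There is a constant $C$, depending only on $N,\xi,K$ and $f$, such that
\begin{equation}\label{order}
\frac1C\Big(\sqrt{\kappa\zeta}+M\,\Theta_\xi(\zeta/M)\Big)\leq c_-\leq c_+\leq C\Big(\sqrt{\kappa\zeta}+M\,\Theta_\xi(\zeta/M)\Big).
\end{equation}
In particular, for $\xi>1$, both speeds are of order $\sqrt{\kappa\zeta}+\min(M,\sqrt{M\zeta})$. For $\xi=1$, (\ref{order}) holds after multiplying $\Theta_1(\zeta/M)$ by $\log^2(2+\zeta/M)$ in the upper bound. The upper bounds do not require (\ref{Sc}).
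\end{theorem}

The proof is given in Subsection \ref{sub main}.

\begin{remark}
The speed stays bounded away from zero as $\kappa$ and $\eta$ tend to zero under (\ref{Sc}), even for ignition nonlinearities, although the laminar speed vanishes. In this limit, and for $\xi>1$, it grows linearly in $M$ up to $M=\zeta$ and then bends to $\sqrt{M\zeta}$. Since the drift is white in time, the bound by $M$ cannot come from a bound on the velocity. Indeed it is false for $\xi<1$, where the speed is set by the small eddies whose turnover time equals the reaction time.
\end{remark}

Damk\"ohler's second law holds with its exact constant.

\begin{theorem}[large drift, small reaction or large diffusion]\label{sharp}
Assume (\ref{cf}), (\ref{cQ1}), (\ref{cQ2}) and (\ref{Sc}). Then
\begin{equation}\label{limit}
\frac{c_\pm}{\sqrt{\zeta(\kappa+M)}}\longrightarrow c_0(f)\quad\hbox{as}\quad\frac{\zeta}{\kappa+M}\longrightarrow0,
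\end{equation}
uniformly in all the other data once $N,\xi,K$ and $f$ are fixed.
\end{theorem}

This theorem is proved in Subsection \ref{sub sharp}. On bounded time intervals, the convergence of equations with transport noise to equations with an eddy diffusivity goes back to Galeati \cite{Gal} (see \cite{FGL} for nonlinear equations). The difficulty in (\ref{limit}) is that time tends to infinity first, along an infinite front.

For KPP nonlinearities and $N\geq3$, neither the limit nor the condition (\ref{Sc}) is needed.

\begin{theorem}\label{exact}
Assume that $N\geq3$ and that (\ref{cf}), (\ref{kpp}), (\ref{cQ1}) and (\ref{cQ2}) hold. If
\begin{equation}\label{weak}
KM\zeta f'(0)\leq(\kappa+M)^2,
\end{equation}
and in particular if $M\geq K\zeta f'(0)$, then
\begin{equation}\label{identity}
c_-=c_+=2\sqrt{\zeta f'(0)(\kappa+M)}.
\end{equation}
\end{theorem}

Since $\Theta_\xi(y)\log^2y=o(\sqrt y)$ as $y\to+\infty$, the upper bound in Theorem \ref{main} shows that a condition such as (\ref{weak}) is necessary.

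\begin{corollary}
Assume that $N\geq3$ and that (\ref{cf}), (\ref{kpp}), (\ref{cQ1}) and (\ref{cQ2}) hold. If $\kappa/M$ is small enough, then (\ref{identity}) is true for all small $\zeta$ and false for all large $\zeta$. In particular, $c_-$ and $c_+$ are not real analytic functions of $\zeta\in(0,+\infty)$.
\end{corollary}

\begin{remark}[what remains open]
We do not prove that $c_-=c_+$ outside the range of Theorem \ref{exact}. The first law is obtained up to constants, and a logarithmic gap remains at $\xi=1$. All the proofs use the fact that the drift is white in time.
\end{remark}

\subsection{Outline of the paper}
Section \ref{proof} contains the results which hold in every dimension. In Subsection \ref{sub main}, we bound the exponential moments of a passive particle by means of a multiscale Lyapunov function, which gives the upper bound in (\ref{order}). The lower bound follows from the equation for two-point correlations. In Subsection \ref{sub sharp}, we compare (\ref{eq}) with a deterministic equation in weighted norms and obtain (\ref{limit}). Section \ref{N3} contains the proof of Theorem \ref{exact}.

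\section{Proofs of the estimates in any dimension $N$}\label{proof}

We first fix some notation and recall standard facts. We write
$$D:=\kappa+M,\qquad L:=\sup_{0<u\leq1}f(u)/u,\qquad s:=x\cdot e.$$
One has $W(t,x)=\sqrt2\sum_j\sigma_j(x)w_j(t)$, where $w=(w_j)_j$ is a sequence of independent Brownian motions and the $\sigma_j$ are smooth divergence free fields with $\sum_j\sigma_j(x)\otimes\sigma_j(y)=Q(x-y)$. Note that $\sum_j\sigma_j\cdot\nabla\sigma_j=0$ and that $|Q|\leq1$ in operator norm. As $W(Mt,x)$ has the same law as $\sqrt M\,W(t,x)$, the It\^o form of (\ref{eq}) is
\begin{equation}\label{ito}
du=\big(D\Delta u+\zeta f(u)\big)dt+\sqrt M\,\nabla u\cdot dW.
\end{equation}
Since $\kappa>0$, the variational theory \cite{KR} applies in $L^2$ spaces with exponential weights. For Lipschitz reactions vanishing at $0$ and data of at most exponential growth, it gives existence, uniqueness, the comparison principle and It\^o's formula in the weak sense. In particular $0\leq u\leq1$ and, for $\Gamma\in C^2([0,1])$, the field $v=\Gamma(u)$ satisfies
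\begin{equation}\label{chain}
dv=(D\Delta v+g)\,dt+\sqrt M\,\nabla v\cdot dW,\qquad g:=\zeta\Gamma'(u)f(u)-\kappa\Gamma''(u)|\nabla u|^2.
\end{equation}

The law of $u$ is invariant under the translations orthogonal to $e$. For any field $F$ with this property and any $\nu\in\R$, we set
$$[F]_\nu:=\int_\R\E F(se)\,e^{\nu s}ds,\qquad[F]:=[F]_0.$$
The mean profile solves $\bar u_t=D\bar u_{ss}+\zeta\E f(u)$, with $0\leq\E f(u)\leq L\bar u$. Hence, on bounded time intervals, $\bar u$ and $1-\bar u$ have Gaussian decay at $+\infty$ and $-\infty$ respectively. This justifies the integrations in $s$ below. Comparison with the heat equation also gives $\int_{-\infty}^0(1-\bar u(T,s))ds=O(\sqrt T)$ as $T\to+\infty$. We integrate (\ref{chain}) with $\Gamma(u)=u$ and with $\Gamma(u)=u^2$, and we use $u_0^2-u^2\leq2(1-u)\mathbf 1_{\{s<0\}}$. This gives
\begin{equation}\label{balance}
\zeta\int_0^T[f(u)]\,dt=m(T),\qquad\kappa\int_0^T[|\nabla u|^2]\,dt\leq m(T)+O(\sqrt T).
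\end{equation}
In particular, $m$ is nondecreasing.

Finally, we need two facts from \cite{Kun}. The equation $d\phi_t=\sqrt M\,W(dt,\phi_t)$ generates a flow of volume preserving diffeomorphisms of $\R^N$. Next, let $B$ be a Brownian motion independent of $W$, let $\E^B$ be the expectation over $B$ alone, and let
$$dX_t=\sqrt M\,W(dt,X_t)+\sqrt{2\kappa}\,dB_t,\qquad X_0=0.$$
By the representation along backward characteristics and the symmetries of $W$, the value at a given $(t,x)$ of the solution of (\ref{ito}) with $f=0$ has the same law as $\E^Bu_0((x-X_t)\cdot e)$.

\subsection{Case of an arbitrary drift (proof of Theorem \ref{main})}\label{sub main}

We begin with the main estimate. For $\lambda>0$, let
$$Z_t:=\E^Be^{\lambda e\cdot X_t}\quad\hbox{and}\quad\Lambda(\lambda):=\limsup_{t\to+\infty}\frac{\E\log Z_t}t.$$
After averaging over $W$, the process $X$ is a Brownian motion with generator $D\Delta$. Jensen's inequality then gives $\Lambda(\lambda)\leq D\lambda^2$. For large $\lambda$, much more is true.

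\begin{proposition}\label{prop}
There is $C=C(N,\xi,K)$ such that, for $\lambda=2^n$ and any integer $n\geq1$,
$$\frac{\Lambda(\lambda)}\lambda\leq4\kappa\lambda+CM\times\left\{\begin{array}{ll}1&\hbox{if }\xi>1,\\ n^2&\hbox{if }\xi=1,\\ \lambda^{1-\xi}&\hbox{if }\xi<1.\end{array}\right.$$
\end{proposition}

\begin{remark}
Cranston, Scheutzow and Steinsaltz \cite{CSS} proved by chaining that a Lipschitz stochastic flow spreads a bounded set at most linearly in time. Their bound depends on the Lipschitz constant, which blows up as $\eta\to0$. We build the chaining into a single function, to which It\^o's formula is applied. Its nested form, with one temperature for each scale, is borrowed from the theory of spin glasses \cite{Gue}.
\end{remark}

\textbf{Proof of Proposition \ref{prop}.} Let $\epsilon_1,\dots,\epsilon_n$ be positive numbers with sum at most $1$, to be chosen later. For $0\leq k\leq n$, we set $\beta_k:=2^k$ and $\ell_k:=1+\epsilon_1+\dots+\epsilon_k\in[1,2]$. We put $r_0:=1$ and, for $1\leq k\leq n$,
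$$r_k:=\frac1{\beta_{k-1}\epsilon_k},\qquad U_k(z):=\ell_k\sqrt{|z|^2+\beta_k^{-2}}.$$
The function $U_k$ is convex and $\ell_k$-Lipschitz, with bounded second derivatives. Let $\mu_t$ be the law of $X_t$ given $W$. Omitting $t$ from the notation $h_k$, we define
\begin{align*}
h_{n-1}(x)&:=\frac1{\beta_n}\log\int e^{-\beta_nU_n(y-x)}\mu_t(dy),\\
h_{k-1}(x)&:=\frac1{\beta_k}\log\int e^{\beta_k(h_k(y)-U_k(y-x))}dy\qquad(1\leq k<n),\\
\Phi_t&:=\frac1{\beta_0}\log\int e^{\beta_0(h_0(y)+e\cdot y)}dy.
\end{align*}
Each $h_{k-1}$ is bounded above and $\ell_k$-Lipschitz. At $t=0$, a downward induction gives $h_{k-1}(x)\leq C'-\ell_k|x|$, so that $\Phi_0$ is finite. Here and in Claim 1, $C'$ may depend on $n$ and on the $\epsilon_k$.

We associate with these formulas a Markov chain $(x_0,\dots,x_n)$. The law of $x_0$ is the normalized integrand in the definition of $\Phi_t$. Given $x_{k-1}$, the law of $x_k$ is the normalized integrand in the definition of $h_{k-1}(x_{k-1})$. We denote by $\mathbf E$ the expectation for this chain, with $t$ and $W$ fixed. We put $z_k:=x_k-x_{k-1}$ and introduce the square summable sequences
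$$\alpha_0:=\sqrt{2M}\big(e\cdot\sigma_j(x_0)\big)_j,\qquad\alpha_k:=-\sqrt{2M}\Big(\nabla U_k(z_k)\cdot\big(\sigma_j(x_k)-\sigma_j(x_{k-1})\big)\Big)_j.$$
The proof rests on three claims, which are established afterwards.

\vskip0.2cm
\noindent{\bf $\bullet$ Claim 1:} $\lambda^{-1}\log Z_t\leq\Phi_t+C'$ for all $t$.

\vskip0.2cm
\noindent{\bf $\bullet$ Claim 2:} $\Phi_t$ is an It\^o process with bounded coefficients, and its drift is at most
$$4\kappa\lambda+\frac12\sum_{k=0}^n\beta_k\,\mathbf E|\alpha_k+\dots+\alpha_n|^2.$$

\noindent{\bf $\bullet$ Claim 3:} $\mathbf E|z_k|^2\leq(N+3)^2r_k^2$ for $1\leq k\leq n$.

\vskip0.2cm
We have $|\alpha_0|^2=2M$ and, by (\ref{cQ2}),
$$|\alpha_k|^2=4M\,\nabla U_k(z_k)\cdot(I-Q(z_k))\nabla U_k(z_k)\leq16KM|z_k|^\xi.$$
Since $\xi<2$, Claim 3 gives $\mathbf E|\alpha_k|^2\leq CMr_k^\xi$ for $0\leq k\leq n$. Claims 1 and 2 and Minkowski's inequality then yield
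\begin{equation}\label{sum}
\frac{\Lambda(\lambda)}\lambda\leq4\kappa\lambda+CM\sum_{k=0}^n2^k\Big(\sum_{i=k}^nr_i^{\xi/2}\Big)^2.
\end{equation}
If $\xi>1$, we choose $\epsilon_i=1/(2i^2)$. The term of index $k$ in (\ref{sum}) is then at most $C(k+1)^{2\xi}2^{k(1-\xi)}$, which is summable. If $\xi<1$, we choose $\epsilon_i=1/(2(n+1-i)^2)$. This term is then at most $C(n+1-k)^{2\xi}2^{k(1-\xi)}$, and the sum is at most $C\lambda^{1-\xi}$. If $\xi=1$, we choose $\epsilon_i=1/n$, and each term is at most $Cn$. It remains to check the claims.

\vskip0.3cm
{\bf\underline{Proof of Claim 1}:} Let $I_k(\beta):=\beta^{-1}\log\int e^{\beta(h_k(x)+e\cdot x)}dx$, so that $\Phi_t=I_0(\beta_0)$. The function $h_k(x)+e\cdot x$ is $3$-Lipschitz, hence its supremum is at most $I_k(\beta_k)+C'$. It follows that $I_k(\beta_{k+1})\leq I_k(\beta_k)+C'$. Since $\ell_k>1$ for $k\geq1$, Fubini's theorem shows that the differences $I_{k-1}(\beta_k)-I_k(\beta_k)$, for $1\leq k<n$, and $I_{n-1}(\beta_n)-\lambda^{-1}\log Z_t$ are finite deterministic constants. Combining these relations gives the claim.

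\vskip0.3cm
{\bf\underline{Proof of Claim 2}:} We use the following computation. Let $F(t,y)$ be a family of It\^o processes with drifts $p(t,y)$ and martingale parts $\gamma(t,y)\cdot dw$. Suppose that $p$ and $\gamma$ are bounded, and that $F(0,\cdot)$ is deterministic with $\int e^{\beta F(0,y)}dy<\infty$. Then $\E e^{2\beta F(t,y)}\leq C_te^{2\beta F(0,y)}$, so the stochastic Fubini theorem applies to $\int e^{\beta F}dy$. By It\^o's formula, $H:=\beta^{-1}\log\int e^{\beta F}dy$ is finite and satisfies
\begin{equation}\label{softmax}
dH=\Big(\langle p\rangle+\frac\beta2\big(\langle|\gamma|^2\rangle-|\langle\gamma\rangle|^2\big)\Big)dt+\langle\gamma\rangle\cdot dw,
\end{equation}
where $\langle\cdot\rangle$ is the average with weight $e^{\beta F}$.

Let now $x_0,\dots,x_{n-1}$ move with the flow $\phi_t$, and let $x_n=X_t$. All these points are martingales. Since $U_k$ is convex, $-U_k(z_k)$ has a bounded nonpositive drift, and the coefficient of $dw$ is $\alpha_k$. For $k=n$ there is also a term in $dB$, whose quadratic variation grows at a rate at most $8\kappa$.

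We show by downward induction on $k$ that $h_{k-1}(\phi_t(y'))$ is an It\^o process with coefficients bounded uniformly in $y'$, that the coefficient of $dw$ is $\mathbf E(\alpha_k+\dots+\alpha_n\mid x_{k-1})$, and that the drift is at most
$$4\kappa\lambda+\frac12\sum_{i=k}^n\beta_i\,\mathbf E\big(|\alpha_i+\dots+\alpha_n|^2\mid x_{k-1}\big).$$
Both expressions are evaluated at $x_{k-1}=\phi_t(y')$. For $k=n$, this is the computation (\ref{softmax}) with $\E^B$ in place of $\int dy$. The integral in $dB$ has zero mean under $\E^B$, and its quadratic variation adds at most $4\kappa\lambda$ to the drift. For $k<n$, the flow preserves volume, so that
$$h_{k-1}(\phi_t(y'))=\frac1{\beta_k}\log\int\exp\Big(\beta_k\big(h_k(\phi_t(y))-U_k(\phi_t(y)-\phi_t(y'))\big)\Big)dy.$$
We apply (\ref{softmax}) with $\gamma=\mathbf E(\alpha_k+\dots+\alpha_n\mid x_{k-1},x_k)$, drop the term $-|\langle\gamma\rangle|^2$ and use Jensen's inequality. This completes the induction. The same step, with $e\cdot\phi_t(y)$ in place of $-U_k$, gives the statement for $\Phi_t$.

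\vskip0.3cm
{\bf\underline{Proof of Claim 3}:} With respect to $dx_0\cdots dx_{n-1}\,\mu_t(dx_n)$, the chain has a density proportional to
$$\exp\Big(\beta_0\,e\cdot x_0-\sum_{i=1}^n(\beta_i-\beta_{i-1})h_{i-1}(x_{i-1})-\sum_{i=1}^n\beta_iU_i(z_i)\Big).$$
We condition on $x_n$ and on all the $z_i$ with $i\neq k$. A change of $z_k$ translates $x_0,\dots,x_{k-1}$ together and does not move the other points. Hence $z_k$ has a conditional density $\pi(z)$ proportional to $e^{G(z)-\beta_kU_k(z)}$, where
$$|\nabla G|\leq\beta_0+\sum_{i=1}^k(\beta_i-\beta_{i-1})\ell_i\leq\beta_{k-1}\ell_{k-1}+(\beta_k-\beta_{k-1})\ell_k=\beta_k\ell_k-\frac1{r_k}.$$
In particular $\pi$ decays exponentially. Moreover, $\beta_k\,z\cdot\nabla U_k(z)\geq\beta_k\ell_k|z|-2$. The identity $\int\nabla\cdot(|z|z\,\pi)\,dz=0$ therefore gives
$$(N+1)\int|z|\,\pi=\int|z|\,z\cdot(\beta_k\nabla U_k-\nabla G)\,\pi\geq\frac1{r_k}\int|z|^2\pi-2\int|z|\,\pi.$$
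The claim follows from the Cauchy--Schwarz inequality, and Proposition \ref{prop} is proved.\hfill$\Box$

\vskip0.45cm
\textbf{Proof of Theorem \ref{main}.} We start with the upper bound. By comparison, $u$ is at most $e^{L\zeta t}$ times the solution without reaction. Since $u_0(s)\leq e^{-\lambda s}$, we get $\bar u(t,s)\leq\E\min(1,e^{L\zeta t-\lambda s}Z_t)$. Integrating over $s>0$ leads to
$$m(t)\leq1+\lambda^{-1}\big(1+L\zeta t+\E(\log Z_t)_+\big).$$
As $\log Z_t\geq\lambda\E^B(e\cdot X_t)$, the negative part of $\log Z_t$ has mean $O(\sqrt t)$. Consequently,
\begin{equation}\label{upper}
c_+\leq\frac{L\zeta+\Lambda(\lambda)}\lambda\quad\hbox{for all }\lambda>0,\qquad\hbox{and in particular}\quad c_+\leq2\sqrt{L\zeta D}.
\end{equation}
The second inequality is enough when $\zeta\leq\max(\kappa,M)$. Otherwise, let
$$\lambda_0:=\left\{\begin{array}{ll}\sqrt{\zeta/\kappa}&\hbox{if }\xi>1,\vspace{2pt}\\ \min\big(\sqrt{\zeta/\kappa},\,(\zeta/M)^{1/(2-\xi)}\big)&\hbox{if }\xi\leq1.\end{array}\right.$$
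Then $\lambda_0>1$. We take $\lambda=2^n\in(\lambda_0,2\lambda_0]$ in (\ref{upper}), and Proposition \ref{prop} gives the stated bounds.

For the lower bound, we introduce
$$a(z):=\kappa I+M(I-Q(z))\quad\hbox{and}\quad\tau(r):=\int_0^r\frac{\rho\,d\rho}{\kappa+Mb(\rho)}.$$
Up to a constant, $\tau(r)$ is the mean time that two particles need in order to separate to the distance $r$. By (\ref{cQ1}), (\ref{cQ2}) and (\ref{Sc}), we have for $\rho\leq r$
$$2K\big(\kappa+Mb(\rho)\big)\geq\kappa+M\min(\rho,1)^\xi\geq(\rho/r)^\xi\big(\kappa+M\min(r,1)^\xi\big).$$
Since $\xi<2$, it follows that
\begin{equation}\label{tau}
\tau(r)\leq\frac{Cr^2}{\kappa+M\min(r,1)^\xi}.
\end{equation}
We write $\delta_zF(x):=F(x+z/2)-F(x-z/2)$, and we use the following lemma.

\begin{lemma}\label{yaglom}
Let $v$ and $g$ be as in (\ref{chain}), let $\nu\in\R$, and set $S(t,z):=[(\delta_zv(t))^2]_\nu$. If $0\leq t_0<t_1$ and $|\nu|r\leq1$, then the average of $\int_{t_0}^{t_1}S(t,z)dt$ over the sphere $|z|=r$ is at most
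$$4\,\tau(r)\,\sup_{|z|\leq r}\Big(S(t_1,z)+\int_{t_0}^{t_1}\big[\kappa|\nabla v|^2+|\delta_zv|\,|\delta_zg|\big]_\nu\,dt\Big).$$
\end{lemma}

We finish the proof of the theorem first. Fix $\theta<\theta_1<\theta_2<1$ and a smooth nondecreasing function $\Gamma$, equal to $0$ on $[0,\theta_1]$ and to $1$ on $[\theta_2,1]$. For $v=\Gamma(u)$ we have $v(1-v)\leq Cf(u)$, and (\ref{balance}) gives
\begin{equation}\label{apriori}
\int_0^T\big[\zeta v(1-v)+\kappa|\nabla v|^2+|g|\big]dt\leq Cm(T)+O(\sqrt T).
\end{equation}
By (\ref{upper}), $m(T)=O(T)$. We can thus find $t_1\in[T/2,T]$ with $[|\nabla v(t_1)|^2]=O(1)$. For fixed $r$, this gives $S(t_1,z)=O(1)$ uniformly in $|z|\leq r$, where we take $\nu=0$.

The mean of $v$ goes from $1$ at $s=-\infty$ to $0$ at $s=+\infty$, so that $[\delta_zv]=-z\cdot e$. For $v,v'\in[0,1]$ one has $|v-v'|\leq(v-v')^2+v(1-v)+v'(1-v')$. Therefore
$$|z\cdot e|\leq S(t,z)+2[v(1-v)]\quad\hbox{for all }t\hbox{ and }z.$$
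We integrate over $t\in(0,t_1)$ and average over $|z|=r$. Lemma \ref{yaglom}, the bound $|\delta_zv|\leq1$ and (\ref{apriori}) yield
$$rT\leq C\big(\tau(r)+\zeta^{-1}\big)m(T)+O(\sqrt T).$$
Hence, with $C$ depending only on $N$ and $f$,
\begin{equation}\label{lower}
c_-\geq\frac1C\,\sup_{r>0}\frac r{\tau(r)+\zeta^{-1}}.
\end{equation}
We now use (\ref{tau}). The choice $r=\sqrt{\kappa/\zeta}$ gives $Cc_-\geq\sqrt{\kappa\zeta}$. If $\zeta\leq M$, the choice $r=\sqrt{M/\zeta}$ gives $Cc_-\geq\sqrt{M\zeta}$. If $\zeta\geq M$, the choices $r=1$ and $r=(M/\zeta)^{1/(2-\xi)}$ give $Cc_-\geq M$ and $Cc_-\geq M(\zeta/M)^{(1-\xi)/(2-\xi)}$ respectively. This proves Theorem \ref{main}.\hfill$\Box$

\vskip0.45cm
The lemma is a version, with a source and a weight, of Kraichnan's closed equation for the correlations of a passive scalar \cite{Kr,FGV}. The same equation underlies the proofs of anomalous dissipation in \cite{Row,DGP}.

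\vskip0.3cm
\textbf{Proof of Lemma \ref{yaglom}.} Let $\Sigma(t,x,y):=\E(v(t,x)-v(t,y))^2$. From (\ref{chain}) and It\^o's formula,
$$\partial_t\Sigma=\mathcal L\Sigma-2\kappa\,\E\big(|\nabla v(x)|^2+|\nabla v(y)|^2\big)+2\,\E\big((v(x)-v(y))(g(x)-g(y))\big),$$
where $\mathcal L:=D(\Delta_x+\Delta_y)+2MQ(x-y):\nabla_x\nabla_y$. The function $\Sigma$ depends only on $t$, $z=x-y$ and $s=e\cdot(x+y)/2$. On such functions,
\begin{equation}\label{L}
\mathcal L=2a(z):\nabla_z^2+\frac12\big(D+Me\cdot Q(z)e\big)\partial_s^2.
\end{equation}
We multiply by $e^{\nu s}$ and integrate in $s$ and $t$. The second term of (\ref{L}) gives a nonnegative contribution, because $|Q|\leq1$. Call $J$ the supremum in the statement, and let $F(z):=\int_{t_0}^{t_1}S(t,z)dt$. This function is of class $C^2$ because $\int_{t_0}^{t_1}[|\nabla v|^2]_\nu dt$ is finite. A translation by $\pm z/2$ changes $[\,\cdot\,]_\nu$ by a factor at most $2$, and we obtain
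$$a:\nabla^2F\leq4J\quad\hbox{in }B_r.$$
By (\ref{cQ1}), $\nabla\cdot a=0$ and $a(z)z=(\kappa+Mb(|z|))z$. If $\bar F(\rho)$ is the average of $F$ over $|z|=\rho$, the divergence theorem in $B_\rho$ gives $(\kappa+Mb(\rho))\bar F'(\rho)\leq4J\rho/N$ for $\rho\leq r$. Since $F(0)=0$, the lemma follows by integration.\hfill$\Box$

\subsection{Cases of large drift, small reaction or large diffusion (proof of Theorem \ref{sharp})}\label{sub sharp}

Let $\epsilon:=\sqrt{\zeta/D}$. In the variables $\zeta t$ and $\epsilon x$, the speeds are divided by $\sqrt{\zeta D}$, the covariance becomes $Q(\cdot/\epsilon)$, and the parameters satisfy $\zeta=\kappa+M=1$. We use these variables in the whole subsection. Lemma \ref{yaglom} is unchanged, and (\ref{tau}) gives
\begin{equation}\label{tau2}
\tau(r)\leq Cr^2\quad\hbox{for }r\geq\epsilon.
\end{equation}
We treat two cases in parallel:
\begin{itemize}
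\item[(i)] $c>c_0(f)$, $v=u$, $g(v)=f(v)$ and $\nu=c$;
\item[(ii)] $0<c<c_0(f)$, $v=1-u$, $g(v)=-f(1-v)$ and $\nu<0$ is fixed in Step 3.
\end{itemize}
We write $\|F\|^2:=[|F|^2]_\nu$. In both cases $\|v(t)\|$ is finite, and $g$ is Lipschitz with $g(0)=0$. The constants below may depend on $c$, but not on $\epsilon$. We fix any $t_0\geq0$, take it as the origin of time, and put $v_0:=v(t_0)$. For each realization, $\tilde v$ denotes the solution of
$$\tilde v_t=\Delta\tilde v+g(\tilde v),\qquad\tilde v(0)=v_0.$$

\textbf{\underline{Step 1. Comparison on bounded time intervals}.} We prove that, for small $\epsilon$ and every $T>0$,
\begin{equation}\label{homog}
\int_0^T\|v-\tilde v\|^2dt\leq C_T\,\epsilon^{2/3}\|v_0\|^2.
\end{equation}
The error is proportional to $\|v_0\|^2$, which will allow us to iterate. It\^o's formula gives
\begin{equation}\label{energy}
\frac d{dt}\|v\|^2+2\kappa\|\nabla v\|^2=\nu^2\|v\|^2+2[v\,g(v)]_\nu\leq C\|v\|^2,
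\end{equation}
and the same holds for $\tilde v$ with $\kappa$ replaced by $1$. Let $R:=\epsilon^{1/3}$ and let $\varphi$ be a standard radial mollifier supported in $B_R$. For $|z|\leq R$, we have $S(T,z)\leq C\|v(T)\|^2$ and $[|\delta_zv|\,|\delta_zg|]_\nu\leq C\|v\|^2$. Lemma \ref{yaglom}, together with (\ref{tau2}) and (\ref{energy}), then gives
\begin{equation}\label{smallscales}
\int_0^T\|v-\varphi*v\|^2dt\leq C\int\varphi(z)\int_0^TS(t,z)\,dt\,dz\leq C_TR^2\|v_0\|^2.
\end{equation}
The same bound holds for $\tilde v$, since $\|\tilde v-\varphi*\tilde v\|\leq CR\|\nabla\tilde v\|$.

The field $V:=\varphi*(v-\tilde v)$ vanishes at $t=0$. As $W$ is divergence free, it satisfies
$$dV=\big(\Delta V+\varphi*(g(v)-g(\tilde v))\big)dt+\sqrt M\int v(y)\,\nabla\varphi(x-y)\cdot W(dt,y)\,dy.$$
The covariance is bounded by $1$ and vanishes outside $B_\epsilon$. So the quadratic variation of the last term grows at a rate at most $C\epsilon^N\int|\nabla\varphi(x-y)|^2v(y)^2dy$. Hence
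$$\frac d{dt}\|V\|^2\leq C\|V\|^2+C\|v-\tilde v\|^2+C\epsilon^NR^{-N-2}\|v\|^2.$$
Now $\epsilon^NR^{-N-2}\leq\epsilon^{2/3}=R^2$ because $N\geq2$, and
$$\|v-\tilde v\|\leq\|V\|+\|v-\varphi*v\|+\|\tilde v-\varphi*\tilde v\|.$$
Gronwall's lemma and (\ref{smallscales}) give (\ref{homog}).

In the next two steps we prove that
\begin{equation}\label{det}
\|\tilde v(t)\|^2\leq Ce^{\nu ct}\|v_0\|^2\quad\hbox{for all }t\geq0.
\end{equation}
By (\ref{energy}), only large times need to be considered.

\vskip0.3cm
\textbf{\underline{Step 2. Proof of (\ref{det}) in case (i)}.} We use the weighted energy of \cite{FM,LMN},
$$\mathcal E(\tilde v):=\frac12\|\nabla\tilde v\|^2-[F(\tilde v)]_c,\qquad F(y):=\int_0^yf.$$
In the frame moving at speed $c$, the equation for $\tilde v$ is the gradient flow of this energy:
$$\frac d{dt}\Big(e^{-c^2t}\mathcal E(\tilde v)\Big)=-e^{-c^2t}\|\tilde v_t+c\,\partial_s\tilde v\|^2\leq0.$$
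By (\ref{energy}), $\mathcal E(\tilde v(t))\leq C\|v_0\|^2$ for some $t\in(0,1)$. It is thus enough to prove that $\|\tilde v\|^2\leq C\mathcal E(\tilde v)$.

Let $\alpha:=(c/c_0(f))^2>1$. The nonlinearity $\alpha f$ has a decreasing front $U$ of speed $c$. Define $p$ on $[0,1]$ by $p(U)=-U'$, and let $P(y):=\int_0^yp$. From $pp'-cp+\alpha f=0$ we get $0\leq p(y)\leq cy$ and $cP-p^2/2=\alpha F$. An integration by parts then gives
$$\frac12\|\nabla\tilde v\|^2\geq\Big[-p(\tilde v)\,\partial_s\tilde v-\frac12p(\tilde v)^2\Big]_c=\Big[cP(\tilde v)-\frac12p(\tilde v)^2\Big]_c=\alpha[F(\tilde v)]_c.$$
Thus $\mathc al E(\tilde v)\geq\frac12(1-1/\alpha)\|\nabla\tilde v\|^2$. Finally, $c\|\tilde v\|^2=-2[\tilde v\,\partial_s\tilde v]_c$ implies $\|\tilde v\|\leq(2/c)\|\nabla\tilde v\|$.

\vskip0.3cm
\textbf{\underline{Step 3. Proof of (\ref{det}) in case (ii)}.} Since $f'(1)<0$, there are $\gamma>0$ and $\delta\in(0,1-\theta)$ such that $f(1-y)\geq\gamma y$ on $[0,\delta]$. We fix $\nu<0$ with $\nu^2-2\gamma<\nu c$.

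We recall the spreading theorem of Aronson and Weinberger \cite{AW}: if $\rho$ is large, the solution of $u_t=\Delta u+f(u)$ with datum $(1-\delta)\mathbf 1_{B_\rho}$ tends to $1$ uniformly in $|x|\leq c't$, for each $c'<c_0(f)$. On the other hand, $\tilde v$ is a subsolution of the heat equation with values in $[0,1]$. So there are $\rho',\delta'>0$ such that $\int_{B(x,\rho')}v_0^2\leq\delta'$ implies $\tilde v(1,\cdot)\leq\delta$ in $B(x,\rho)$. By comparison, it also implies $\tilde v(t,x+cte)\leq\delta$ for $t\geq t_1$, where $t_1$ depends only on $N$, $f$ and $c$. Markov's inequality gives
$$\P\big(\tilde v(t,x+cte)>\delta\big)\leq\frac1{\delta'}\,\E\int_{B(x,\rho')}v_0^2,\qquad\hbox{hence}\quad[\mathbf 1_{\{\tilde v(t)>\delta\}}]_\nu\leq Ce^{\nu ct}\|v_0\|^2.$$
Since $y\,g(y)\leq-\gamma y^2+\gamma\mathbf 1_{\{y>\delta\}}$, we deduce from (\ref{energy}) that
$$\frac d{dt}\|\tilde v\|^2\leq(\nu^2-2\gamma)\|\tilde v\|^2+Ce^{\nu ct}\|v_0\|^2\quad\hbox{for }t\geq t_1.$$
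This gives (\ref{det}) by the choice of $\nu$.

\vskip0.3cm
\textbf{\underline{Step 4. Iteration}.} Let $\omega>0$. For $T\geq1$, the estimates (\ref{energy}), (\ref{homog}) and (\ref{det}) give
$$\|v(T)\|^2\leq C\int_{T-1}^T\|v\|^2dt\leq\big(Ce^{\nu cT}+C_T\epsilon^{2/3}\big)\|v_0\|^2.$$
We choose $T$ large and then $\epsilon$ small, so that the factor in parentheses is at most $e^{(\nu c+\omega|\nu|)T}$. The origin $t_0$ was arbitrary. Returning to the original time and iterating, we obtain
$$\|v(t)\|^2=O\big(e^{(\nu c+\omega|\nu|)t}\big)\quad\hbox{as }t\to+\infty.$$
In case (i), the Cauchy--Schwarz inequality shows that the integral of $\bar u(t,s)$ over $s>(c+2\omega)t$ tends to $0$. Hence $c_+\leq c+2\omega$. In case (ii), it shows that the integral of $1-\bar u(t,s)$ over $s<(c-2\omega)t$ tends to $0$. Hence $c_-\geq c-2\omega$. As $\omega$ and $|c-c_0(f)|$ are arbitrarily small, (\ref{limit}) is proved.\hfill$\Box$

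\section{The KPP case in dimensions $N\geq3$}\label{N3}

In this section we prove Theorem \ref{exact}. Since $L=f'(0)$, the upper bound is contained in (\ref{upper}). For the lower bound, we first show that the exponential solutions of the linear equation remain comparable to their means. This is the second moment method of the theory of directed polymers \cite{Bol}, which was applied to large deviations in space-time random environments in \cite{Yil}.

\begin{lemma}\label{L2}
Let $N\geq3$ and $KM\lambda^2\leq D$. Write the solution of (\ref{ito}) with $f=0$ and datum $e^{-\lambda s}$ as $e^{-\lambda s+D\lambda^2t}\mathcal Z(t,x)$. Then $\mathcal Z(t,\cdot)$ is stationary with mean $1$, and
$$\E\big(\mathcal Z(t,x)\mathcal Z(t,x+z)\big)\leq\bar\Psi(z),$$
where $\bar\Psi$ is bounded, independent of $t$, and tends to $1$ at infinity.
\end{lemma}

{\bf Proof.} Stationarity follows from that of $W$, and the mean is given by the heat equation. Call $\Psi(t,z)$ the above correlation. It is bounded on bounded time intervals, and (\ref{L}) gives
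$$\partial_t\Psi=2\nabla\cdot(a\nabla\Psi)+2M\lambda^2\,(e\cdot Qe)\,\Psi,\qquad\Psi(0,\cdot)=1.$$
Let
$$G(z):=\frac1{N-1}\int_{|z|}^{+\infty}\frac{\min(1,\rho^{1-N})}{\kappa+Mb(\rho)}\,d\rho.$$
This function is bounded and Lipschitz, it tends to $0$ at infinity, and $\nabla\cdot(a\nabla G)=-|z|^{-1}\mathbf 1_{B_1}$. By (\ref{cQ1}) and (\ref{cQ2}), $\kappa+Mb(\rho)$ is at least $D\rho^2/K$ for $\rho\leq1$ and equals $D$ for $\rho\geq1$. Thus $G(z)\leq K/(2D|z|)$ in $B_1$. The function $\bar\Psi:=1+2M\lambda^2G$ is therefore at most $2/|z|$ in $B_1$. Since $e\cdot Qe\leq\mathbf 1_{B_1}$, it is a stationary weak supersolution. The comparison principle concludes the proof.\hfill$\Box$

\vskip0.45cm
{\bf Proof of Theorem \ref{exact}.} We fix positive numbers
$$\gamma<\zeta f'(0),\qquad\lambda<\sqrt{\gamma/D},\qquad c<2D\lambda.$$
It is enough to prove that $c_-\geq c$. By (\ref{weak}), Lemma \ref{L2} applies to $\lambda$. There is $\alpha\in(0,1)$ such that $\zeta f(y)\geq\gamma y(1-y/\alpha)$ on $[0,1]$. Hence $u\geq\alpha\hat u$, where $\hat u$ solves (\ref{ito}) with datum $u_0$ and with the logistic reaction $\gamma y(1-y)$ in place of $\zeta f(y)$.

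\vskip0.3cm
\textbf{\underline{Step 1. Exponential data}.} Let $c_\lambda:=D\lambda+\gamma/\lambda$ and $\sigma:=s-c_\lambda t$. Let $v$ be the solution with the logistic reaction and the datum $\min(1,e^{-\lambda s})$. The field $e^{-\lambda\sigma}\mathcal Z$ solves the equation with the linear reaction $\gamma y$. So $Y:=e^{-\lambda\sigma}\mathcal Z-v$ is nonnegative, and its mean satisfies
$$\bar Y_t=D\bar Y_{ss}+\gamma\bar Y+\gamma\E v^2.$$
Choose $\lambda'$ with $\lambda<\lambda'<\min(2\lambda,\sqrt{\gamma/D})$. Then $c_{\lambda'}<c_\lambda$ and $\bar Y(0,s)\leq e^{-\lambda's}$. By Lemma \ref{L2},
$$\E v^2\leq\min\big(1,\bar\Psi(0)e^{-2\lambda\sigma}\big)\leq\bar\Psi(0)e^{-\lambda'\sigma}.$$
A large multiple of $e^{-\lambda'\sigma}$ is thus a supersolution, and
\begin{equation}\label{Y}
\bar Y\leq C'e^{-\lambda'\sigma},
\end{equation}
where $C'$ does not depend on $t$ and $s$.

\vskip0.3cm
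\textbf{\underline{Step 2. Removal of the tail}.} For $p\in\R$, let $\hat u^p$ be the logistic solution with datum $u_0(s-p-1)$. Let $Y^p$ be the solution with the linear reaction and the datum $e^{-\lambda s}\mathbf 1_{\{s>p\}}$. The logistic reaction, extended by $0$ for $y\geq1$, is $\gamma$-Lipschitz. By comparison, $v\leq\hat u^p+Y^p$, that is,
\begin{equation}\label{split}
\hat u^p\geq e^{-\lambda\sigma}\mathcal Z-Y-Y^p.
\end{equation}
If $\mathcal N$ is a standard normal variable, the mean of $Y^p$ is
\begin{equation}\label{Yp}
\bar Y^p(t,s)=e^{-\lambda\sigma}\,\P\big(s-2D\lambda t+\sqrt{2Dt}\,\mathcal N>p\big).
\end{equation}

Let $\delta\in(0,1/5)$. By Lemma \ref{L2}, we can choose many distant points $y_1,\dots,y_J$, orthogonal to $e$, so that $J^{-1}\sum_j\mathcal Z(t,x+y_j)$ has variance at most $\delta$ for all $t$ and $x$. We fix $\sigma_0$ such that $8C'e^{-(\lambda'-\lambda)\sigma_0}\leq\delta$.

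Given $t$ and $s\leq ct$, we put $s':=c_\lambda t+\sigma_0$ and $p:=s'-s-1$, and we average (\ref{split}) over the points $s'e+y_j$. The average of $\mathcal Z$ is at least $1/2$ with probability at least $1-4\delta$. As $c<2D\lambda$, (\ref{Yp}) shows that $\bar Y^p(t,s')\to0$ when $t\to+\infty$, uniformly in $s\leq ct$. By (\ref{Y}) and Markov's inequality, for large $t$, the average of $Y+Y^p$ is at most $e^{-\lambda\sigma_0}/4$ with probability at least $1-\delta$. Moreover, $\hat u^p(t,s'e+\cdot)$ has the same law as $\hat u(t,se+\cdot)$. We conclude that, for all large $t$ and all $s\leq ct$,
\begin{equation}\label{warm}
\P\Big(A(t,s)\geq\frac\alpha4e^{-\lambda\sigma_0}\Big)\geq1-5\delta,\qquad\hbox{where }A(t,s):=\frac1J\sum_{j=1}^Ju(t,se+y_j).
\end{equation}

\textbf{\underline{Step 3. Conclusion}.} Let $(t,s)$ be uniformly distributed, independently of $W$, in the rectangle
$$\mathcal R_T:=[(1-\delta)T,T]\times[0,c(1-\delta)T].$$
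By (\ref{balance}) and (\ref{upper}), the integral of $\E(f(u)+|\nabla u|^2)$ over $\mathcal R_T$ is $O(T)$, while the area of $\mathcal R_T$ is of order $T^2$. Hence $f(u(t,se))$ and $A(t,s)-u(t,se)$ tend to $0$ in probability as $T\to+\infty$. Since $f>0$ on $(0,1)$, it follows that $u(t,se)$ tends to $1$ in probability on the event in (\ref{warm}). The average of $\bar u$ over $\mathcal R_T$ is therefore at least $1-5\delta-o(1)$. Finally, for every $t\leq T$,
$$m(T)\geq m(t)\geq\int_0^{c(1-\delta)T}\bar u(t,s)\,ds-O(\sqrt T).$$
Averaging in $t$ gives $c_-\geq(1-5\delta)(1-\delta)c$. We let $\delta\to0$, and Theorem \ref{exact} is proved.\hfill$\Box$

\end{document}
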